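\documentclass{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vp}{\varphi}
\newcommand{\qed}{\hfill$\blacksquare$}
\begin{document}

\centerline{\bf\Large Ancient solutions of the conical K\"ahler-Ricci flow}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Phong, Song, Sturm and Wang identified the forward limit of the normalized Ricci flow on a sphere with cone points. We study the solutions which also exist for all negative time, in every dimension, without assuming noncollapsing, curvature bounds or symmetry. They satisfy Perelman's estimates with constants depending only on the dimension. We deduce that a log Fano pair with semipositive boundary components has exactly one ancient solution if and only if its $\alpha$-invariant exceeds $1$. We determine all marked spheres which carry an ancient solution of nonconstant curvature. We also show that the Tian-Yau metric on the complement of any smooth anticanonical divisor in a Fano manifold is the backward limit of a smooth collapsed ancient flow on the compact manifold.
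\end{abstract}

\section{Introduction}

Let $X$ be a projective manifold of dimension $n$ and let $\beta=\sum_{j=1}^k\beta_j[D_j]$, with $0<\beta_1\le\dots\le\beta_k<1$, be a divisor with simple normal crossings. We assume throughout that $-(K_X+\beta)$ is ample and that each $\mathcal O(D_j)$ has a smooth metric of semipositive curvature. This covers all Fano manifolds ($\beta=0$) and all marked spheres with $\sum\beta_j<2$. Fix a K\"ahler form $\omega_0\in 2\pi c_1(-K_X-\beta)$, sections $\sigma_j$ defining $D_j$, and a smooth volume form $dV$ such that
$$
\mu=\frac{dV}{\prod_j|\sigma_j|^{2\beta_j}}\qquad\hbox{satisfies}\qquad \Ric(\mu)=\omega_0+2\pi\beta .
$$

For $t<0$ we always write $\tau=-t$. The conical K\"ahler-Ricci flow is
\begin{equation}\label{flow}
\dot\vp=\log\frac{\omega^n}{\mu},\qquad \omega=\omega(t)=\tau\omega_0+\ddb\vp>0 ,
\end{equation}
so that $\partial_t\omega=-\Ric(\omega)+2\pi\beta$. Solutions $\vp$ are required to be continuous and, after the initial time, smooth away from $\beta$. A solution is \emph{ancient} if it is defined for all $t<0$. We identify solutions with the same $\omega$.

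The metrics $\omega/\tau$ solve the normalized flow with time $-\log\tau$, so ancient solutions are the complete trajectories of the normalized flow. If $\psi$ is continuous and $\omega_0$-psh and $T\ge1$, let
$$
S_T\psi=\vp(-1),\qquad\hbox{where $\vp$ is the solution with }\vp(-T)=T\psi .
$$
Up to constants, $S_T$ is the normalized flow for time $\log T$. An ancient solution is \emph{Einstein} if $\omega(t)=\tau\omega(-1)$. Then $\omega(-1)$ is a K\"ahler-Einstein metric on $(X,\beta)$.

On the marked sphere put $\beta_k'=\sum_{j<k}\beta_j$, and call $\beta$ stable if $\beta_k'>\beta_k$. In that case the normalized flow converges to a metric of constant curvature \cite{MRS,PSSW1}. Otherwise Phong, Song, Sturm and Wang \cite{PSSW1,PSSW2} proved that it converges to a soliton or a constant curvature metric with weights $\beta_k,\beta_k'$ at two points. On Fano manifolds the forward limit is described in \cite{Ba,CW,CSW,HL}.

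Much less is known in the backward direction, because Perelman's entropy need not be bounded below there. On the smooth $S^2$, Daskalopoulos, Hamilton and \v Se\v sum \cite{DHS} proved that an ancient solution is either round or a King-Rosenau solution. The latter is collapsed and tends to a flat cylinder as $t\to-\infty$. In higher dimensions collapsed ancient Ricci flows have been constructed using symmetry or bundle structures; see for instance \cite{BKN,LW}.

Our first result says exactly when the K\"ahler-Einstein metric is the only complete trajectory. For an $\omega_0$-psh function $\psi$ let $c(\psi)=\sup\{\gamma:\ e^{-\gamma\psi}\in L^1(\mu)\}$. Tian's invariant \cite{T} is $\alpha(X,\beta)=\inf_\psi c(\psi)$. By \cite{DK}, for $\gamma<\alpha(X,\beta)$ the integrals $\int e^{-\gamma(\psi-\sup\psi)}d\mu$ are bounded uniformly in $\psi$.

\begin{theorem}\label{alpha}
The following are equivalent.
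\begin{enumerate}
\item[(a)] $\alpha(X,\beta)>1$.
\item[(b)] The normalized flow converges uniformly in the initial data: there is a K\"ahler-Einstein potential $\eta$ with $\sup_\psi\osc(S_T\psi-\eta)\to0$ as $T\to\infty$.
\item[(c)] There is exactly one ancient solution.
\item[(d)] There is a K\"ahler-Einstein metric, and every ancient solution is Einstein.
\end{enumerate}
\end{theorem}

Remark: Integrability with an exponent greater than $1$ appears as a sufficient condition for convergence in the work of Phong, \v Se\v sum and Sturm \cite{PSS}. The main point here is (d)$\Rightarrow$(a), which is an existence theorem. For example, every K\"ahler-Einstein Fano manifold with $H^0(X,-K_X)\ne0$ carries a smooth ancient flow which is not Einstein.

On the marked sphere we can remove the assumption that a K\"ahler-Einstein metric exists.

\begin{theorem}\label{sphere}
Let $X=S^2$ and $k\ge3$. There is an ancient solution which is not Einstein if and only if
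\begin{equation}\label{crit}
\beta_j<\sum_{i\ne j}\beta_i\le1\qquad\hbox{for some }j .
\end{equation}
If (\ref{crit}) fails, there is exactly one ancient solution when $\beta$ is stable, and none when it is not.
\end{theorem}

Remark: For $k\le2$ a non-Einstein ancient solution always exists, given either by a soliton or by Theorem \ref{alpha}. For stable $\beta$, (\ref{crit}) reads $\beta_k'\le1$. It holds for the dihedral quotients of $S^2$ and fails for the three Platonic quotients, in agreement with \cite{DHS}.

The next theorem gives a higher dimensional counterpart of the King-Rosenau solution. The flat cylinder is replaced by the complete Ricci-flat metric $\omega_{TY}$ of Tian and Yau \cite{TY}. No stability is assumed.

\begin{theorem}\label{ty}
Let $X$ be a Fano manifold of dimension $n\ge2$, let $\beta=0$, and let $D\in|-K_X|$ be smooth. There is a smooth ancient solution on $X$ such that, as $t\to-\infty$,
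$$
\omega(t)\to\omega_{TY}\ \hbox{ in }C^\infty_{loc}(X\setminus D),\qquad
\frac{\omega(t)}{\tau}\to2\pi[D],\qquad
\lim\frac{\osc\vp(t)}{\tau^{n+1}}\in(0,\infty).
$$
\end{theorem}

Remark: These flows are collapsed, since $\omega_{TY}$ has bounded curvature and unit balls of arbitrarily small volume. The flow determines $D$. Thus each smooth hypersurface of degree $n+1$ gives a different ancient flow on $\mathbb P^n$, with only finitely many holomorphic isometries. The elliptic analogue is the convergence of conical K\"ahler-Einstein metrics to $\omega_{TY}$ as the angle tends to zero, predicted by Donaldson \cite{Do} and studied by Biquard and Guenancia \cite{BiG}.

Theorems \ref{alpha} and \ref{sphere} rest on an estimate which controls the flow backward in time. Let $R=\tr_\omega\Ric(\omega)$, away from $\beta$, and put
$$
F=\vp+\tau\dot\vp,\qquad \hat F=F-\inf_{X}F(\cdot,t).
$$
Then $\hat F/\tau$ is the Ricci potential of $\omega/\tau$, normalized to have infimum zero.

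\begin{theorem}\label{est}
There are constants $C_n$ and $N$, depending only on $n$, with the following properties.
\begin{enumerate}
\item[(i)] If $\vp$ is a solution on $[-T,0)$, then for $0<\tau\le T/4$
$$
|\nabla F|^2+\tau^2|R|\le C_n\Big(\tau+\hat F+\frac{\hat F^2}{T}\Big).
$$
\item[(ii)] There is $C=C(X,\beta,\omega_0)$ such that every ancient solution satisfies, for $\tau\ge1$,
$$
\osc\vp(t)+\tau^2\sup R(t)\le C\big(1+\osc\vp(-1)\big)\,\tau^N .
$$
\item[(iii)] Let $\vp_i$ be solutions on $[-T_i,0)$, with $T_i\to\infty$ and $\vp_i(-1)$ uniformly bounded. Then a subsequence converges to an ancient solution, uniformly on compact subsets of $X\times(-\infty,0)$.
\end{enumerate}
\end{theorem}

Perelman's estimates \cite{SeT}, and their conical versions \cite{LZ}, have constants which depend on the initial metric. Our proof of (i) uses his evolution equations together with the Li-Yau method, as do the estimates for weighted Ricci potentials of Jian, Song and Tian \cite{JST}; see also \cite{JS}. We apply the maximum principle on a time interval whose length is comparable to $\tau+\hat F$ at the point under study. Since $\partial_\tau F=\tau R$, the result can then be integrated backward. Theorem \ref{ty} shows that $N\ge n+1$. We do not determine the best $N$, and we do not prove uniqueness of the non-Einstein solutions constructed here.

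\section{The proofs}

We postpone the proof of Theorem \ref{est} to the last subsection. It uses only the preliminaries below.

\subsection{Preliminaries}

We write $\Delta=\tr_\omega\ddb$, $\Box=\partial_t-\Delta$, $|\nabla h|^2=g^{i\bar j}h_ih_{\bar j}$ and $V=\int\omega_0^n$. We use two facts from the theory of the weak flow \cite{SoT,BG,GLZ}.

\emph{Existence and comparison.} Every continuous $T\omega_0$-psh function is the initial value of a unique solution on $[-T,0)$. A subsolution is a continuous family $\underline\vp$ of $\tau\omega_0$-psh functions, locally uniformly Lipschitz in $t>-T$, with $(\tau\omega_0+\ddb\underline\vp)^n\ge e^{\partial_t\underline\vp}\mu$. It stays below a solution if it does so initially. A maximum of two subsolutions is a subsolution. In particular, for two solutions $\sup(\vp-\vp')$ and $\osc(\vp-\vp')$ are nonincreasing in $t$.

(To see uniqueness in our class, choose an $\omega_0$-psh $\xi$, smooth away from $\beta$ and equal to $-\infty$ on $\beta$. Then apply the classical maximum principle to $\vp(t+\epsilon)+\epsilon\xi-\vp'(t)$.)

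\emph{Approximation.} Replace $\mu$ by $\mu_\epsilon=dV/\prod(|\sigma_j|^2+\epsilon)^{\beta_j}$, and replace the initial value by smooth K\"ahler potentials converging uniformly to it. The resulting smooth solutions $\vp_\epsilon$ converge to $\vp$ uniformly on compact subsets of $X\times(-T,0)$, and smoothly away from $\beta$.

The approximating metrics satisfy $\partial_t\omega=-\Ric(\omega)+\theta$, where $\theta=\Ric(\mu_\epsilon)-\omega_0$. Our assumption on $\mathcal O(D_j)$ gives $\theta\ge0$. For these flows we put $R=\tr_\omega(\Ric-\theta)$. Then $\Box R=|\Ric-\theta|^2\ge R^2/n$. Hence, for $\vp_\epsilon$ and so for $\vp$,
\begin{equation}\label{concave}
\ddot\vp=-R\le\frac{n}{t+T}.
\end{equation}
In particular ancient solutions have $R\ge0$ and are concave in $t$.

By (\ref{concave}), a bound for $\vp$ on a time interval bounds $\dot\vp$ on smaller intervals. Ko\l odziej's estimates \cite{K} say that potentials whose Monge-Amp\`ere densities are bounded in $L^p$, $p>1$, have bounded oscillation and are equicontinuous. So a sequence of solutions which is bounded on compact subintervals of an open interval has a locally uniformly convergent subsequence. The limit is a solution, by comparison with the solutions starting from its time slices.

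Finally, if $\vp$ is a solution then so is its rescaling $\lambda^{-1}\vp(\lambda t)-nt\log\lambda$, whose metric is $\lambda^{-1}\omega(\lambda t)$. Thus $S_{TT'}=S_TS_{T'}$ modulo constants.

\subsection{Proof of Theorem \ref{alpha}}

The first lemma relates integrability to the time the flow needs to bound a potential. This relation is due to Guedj-Zeriahi \cite{GZ} and Di Nezza-Lu \cite{DL}, and we use the subsolution of \cite{GZ}.

\begin{lemma}\label{smooth}
\begin{enumerate}
\item Let $1<\gamma<\gamma'$. If $\vp(-1)=\psi\le0$ and $\int e^{-\gamma'\psi}d\mu\le A$, then $|\vp(t)|\le C(A,\gamma,\gamma',t)$ for $-1+1/\gamma\le t<0$.
\item If $T>1$, every solution on $[-T,0)$ satisfies
$$
\int_X\exp\Big(\frac{\vp(-1)-\vp(-T)}{T-1}\Big)d\mu\le T^nV .
$$
\end{enumerate}
\end{lemma}

\emph{Proof.} Solve $(\omega_0+\ddb\rho)^n=e^{b-\gamma\psi}\mu$ with $\sup\rho=0$. The constant $b$ is bounded. By H\"older's inequality the density is bounded in $L^p$ for some $p>1$, so $\rho$ is bounded. For $s=t+1\in[0,1/\gamma]$ put
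$$
\underline\vp=(1-\gamma s)\psi+(\gamma-1)s\rho+n(s\log s-s)+s\big(b+n\log(\gamma-1)\big).
$$
Then $(\tau\omega_0+\ddb\underline\vp)^n\ge((\gamma-1)s)^ne^{b-\gamma\psi}\mu\ge e^{\partial_t\underline\vp}\mu$. This bounds $\vp$ below at $s=1/\gamma$. The upper bound, and the bounds at later times, follow by comparison with the solution starting from $0$.

For the second part, Jensen's inequality in $t$ bounds the integral by the average over $[-T,-1]$ of $\int e^{\dot\vp}d\mu=\tau^nV$. \qed

The Ding functional is $\mathcal D(\psi)=-E(\psi)-\log\int e^{-\psi}d\mu$, where $E$ is a primitive of $V^{-1}(\omega_0+\ddb\psi)^n$. It is unchanged by adding constants and is continuous under uniform convergence. By Berndtsson's theorems \cite{Be} (see also \cite{BBEGZ}), K\"ahler-Einstein metrics minimize $\mathcal D$, and they form a single orbit of the connected group $\operatorname{Aut}^0(X,\beta)$.

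\begin{lemma}\label{einstein}
Let $\vp$ be ancient and put $\psi_\tau=\vp(-\tau)/\tau$. If $\osc\psi_{\tau_i}$ is bounded for some sequence $\tau_i\to\infty$, then $\vp$ is Einstein.
\end{lemma}

\emph{Proof.} Let $m_1,m_2$ be the probability measures proportional to $\omega^n$ and $e^{-\psi_\tau}\mu$. We have $\tau\partial_\tau\psi_\tau=-F/\tau$, and $F/\tau-\log(m_1/m_2)$ depends only on $\tau$. Hence
$$
\tau\frac{d}{d\tau}\mathcal D(\psi_\tau)=\int\log\frac{m_1}{m_2}\,(dm_1-dm_2)\ge0 .
$$
If $\mathcal D(\psi_\tau)$ is constant, then $F$ is constant in space and the solution is Einstein.

By hypothesis $\mathcal D(\psi_\tau)$ has a finite limit $\mathcal D_\infty$ as $\tau\to\infty$. Rescale by $\tau_i$ and add constants. Theorem \ref{est}(iii) gives a limit solution along which $\mathcal D\equiv\mathcal D_\infty$. This limit is Einstein, so $\mathcal D_\infty=\inf\mathcal D$. By monotonicity $\mathcal D(\psi_\tau)$ is constant. \qed

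\emph{(a) implies (b).} By Lemma \ref{smooth}(1) there are $T_0,C$ with $\osc S_{T_0}\psi\le C$ for all $\psi$. By the semigroup property the same bound holds for every $T\ge T_0$. So ancient solutions exist, by Theorem \ref{est}(iii). Each has $\osc\psi_\tau\le C$, and is Einstein by Lemma \ref{einstein}.

We check that there is only one. Normalize K\"ahler-Einstein potentials by $(\omega_0+\ddb\eta)^n=e^{-\eta}\mu$; they are then uniformly bounded. Let $g_\zeta$, $\zeta\in\mathbb C$, be a holomorphic one-parameter subgroup of $\operatorname{Aut}^0(X,\beta)$. Define $\eta_\zeta$ by $g_\zeta^*(e^{-\eta}\mu)=e^{-\eta_\zeta}\mu$. This is the normalized potential of the pulled back metric. For $x\notin\beta$ the function $\zeta\mapsto\eta_\zeta(x)$ is subharmonic and bounded, hence constant. So the group fixes $\eta$, and the K\"ahler-Einstein metric is unique.

Now for any $\psi_i$ and $T_i\to\infty$, Theorem \ref{est}(iii) shows that a subsequence of $S_{T_i}\psi_i$ converges to $\eta$ modulo constants. This is (b).

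\emph{(b) implies (c), and (c) implies (d).} Each $\psi_\tau$ of an ancient solution lies, modulo constants, in the image of every $S_T$. This gives the first implication. A unique ancient solution equals its own rescalings and so is Einstein, which gives the second.

\emph{(d) implies (a).} Let $\dist(\psi)=\inf_\eta\osc(\psi-\eta)$, the infimum being over K\"ahler-Einstein potentials. It is invariant under $\operatorname{Aut}^0(X,\beta)$. We claim that there is $T>1$ such that
\begin{equation}\label{absorb}
\dist(S_T\psi)<1\qquad\hbox{for all continuous $\omega_0$-psh }\psi .
\end{equation}
The function $\psi\mapsto\dist(S_T\psi)$ is continuous on a convex set and vanishes somewhere. So if the claim fails, there are $T_i\to\infty$ and $\psi_i$ with $\dist(S_{T_i}\psi_i)=1$. After applying automorphisms and adding constants, the functions $S_{T_i}\psi_i$ are uniformly bounded. Theorem \ref{est}(iii) then gives an ancient solution with $\dist(\vp(-1))=1$, contradicting (d).

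Fix $T$ as in (\ref{absorb}) and suppose $\alpha(X,\beta)\le1$. There is an $\omega_0$-psh $\psi$ with $c(\psi)<T/(T-1)$. Multiplying it by a number in $(0,1]$, we arrange that
\begin{equation}\label{window}
1<c(\psi)<\frac{T}{T-1}.
\end{equation}
Choose smooth $\omega_0$-psh functions $\psi_i\downarrow\psi$; we may assume $\psi_i\le0$. Let $\vp_i$ be the solution with $\vp_i(-T)=T\psi_i$. By the first inequality in (\ref{window}), Lemma \ref{smooth}(1) and rescaling, $\vp_i(t_1)$ is uniformly bounded for some $t_1\in(-1,0)$.

By (\ref{absorb}) there are K\"ahler-Einstein potentials $\eta_i$ with $\osc(\vp_i(-1)-\eta_i)\le1$. Comparison gives $\osc(\vp_i(t_1)-|t_1|\eta_i)\le1$. Therefore $\osc\eta_i$ is bounded, and so is $\osc\vp_i(-1)$. Comparison also gives $\sup\vp_i(-1)\ge\sup\vp_i(t_1)-C$. Thus $\vp_i(-1)\ge-C$. By Lemma \ref{smooth}(2) and monotone convergence, $e^{-T\psi/(T-1)}\in L^1(\mu)$. This contradicts (\ref{window}) and proves Theorem \ref{alpha}. \qed

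\subsection{Proof of Theorem \ref{sphere}}

Write $D_j=p_j$ and put $p_k=\infty$. Let $\chi=2-\sum\beta_j$, and let $\beta(q)$ be the weight of $\beta$ at $q$. We take
$$
\omega_0=\chi\ddb\log(1+|z|^2),\qquad
m=\prod_{j<k}|z-p_j|^{-2\beta_j}dx\,dy,\qquad \mu=(1+|z|^2)^{-\chi}m .
$$
Let $d\le1$ be the chordal distance and put
$$
\Sigma=\{q\in S^2:\ \chi+\beta(q)\ge1\}.
$$
This set is either finite or all of $S^2$, and $p_j\in\Sigma$ if and only if $\sum_{i\ne j}\beta_i\le1$.

Since $k\ge3$, a constant curvature metric exists exactly when $\beta$ is stable \cite{Tr,LT}. The smallest value of $c(\psi)$ is attained by $\chi\log d(\cdot,p_k)^2$, so $\alpha=(1-\beta_k)/\chi$. Thus $\alpha>1$ if and only if $\beta_k'>1$, and the stable case follows from Theorem \ref{alpha}.

Assume from now on that $\beta_k'\le\beta_k$. Then $p_k\in\Sigma$, no ancient solution is Einstein, and (\ref{crit}) says that $\Sigma\ne\{p_k\}$. We must show that an ancient solution exists if and only if $\Sigma\ne\{p_k\}$.

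For a solution on $[-T,0)$ and $\tau\le T/4$, both $\dot\vp$ and $R$ are bounded, locally uniformly in time, by (\ref{concave}) and Theorem \ref{est}(i). So $\ddb\dot\vp=\omega_0-R\omega$ holds across the marked points. The measure $\kappa=R\omega/2\pi$ therefore has total mass $\chi$, and
\begin{equation}\label{green}
\dot\vp(z)=a-\int\log d(z,w)^2\,d\kappa(w)
\end{equation}
for a constant $a=a(t)$.

\begin{lemma}\label{conc}
Let $\vp_i$ be solutions on $[-T_i,0)$ with $T_i\to\infty$ and $\osc\vp_i(-1)\to\infty$. Then $a_i(-1)\to-\infty$, and a subsequence of $\omega_i(-1)$ converges to $2\pi\chi\delta_q$ for some $q\in\Sigma$.
\end{lemma}

\emph{Proof.} This is the argument of Brezis and Merle \cite{BM}. We work at $t=-1$. By (\ref{concave}) the mass of $\kappa_i^-$ tends to zero. So along a subsequence $\kappa_i$ and $\kappa_i^+$ converge to a measure $\kappa\ge0$. If $\kappa(\{q\})+\beta(q)<1$, then (\ref{green}) and Jensen's inequality bound the density of $e^{-a_i}\omega_i$ in $L^p$ near $q$, for some $p>1$.

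The area is fixed, so $a_i$ is bounded above. Suppose it is bounded below along a subsequence. Fatou's lemma shows that $d(\cdot,q)^{-2\kappa(\{q\})}\in L^1(\mu)$, that is $\kappa(\{q\})+\beta(q)<1$, for every $q$. Then the densities of $\omega_i$ are bounded in $L^p$, and $\osc\vp_i(-1)$ is bounded. This is a contradiction, so $a_i\to-\infty$.

All the area therefore concentrates at points with $\kappa(\{q\})+\beta(q)\ge1$. Such points lie in $\Sigma$. There is only one, because $\kappa+\beta$ has mass $2$ and at least three atoms. \qed

\begin{lemma}\label{mono}
Write $\omega=f\,m$ and $I(\tau)=\int f^{3/2}dm$. Then $\tau^{-3/2}I(\tau)$ is nondecreasing for $0<\tau\le T/4$.
\end{lemma}

\emph{Proof.} The flow reads $\dot f\,m=\ddb\log f$ on $\mathbb C$. Put $g=f^{1/4}$. Integration by parts gives
$$
I'(\tau)=6\int(g_x^2+g_y^2)\,dx\,dy .
$$
There is no term at infinity, because $f=O(|z|^{-2\chi})$ and $\dot\vp\in W^{1,2}(S^2)$.

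The flat cone metric with area form $m$ satisfies Huber's inequality $L^2\ge4\pi(1-\beta_k')A$ \cite{Hu}. On the Euclidean plane we have the sharp inequality $\pi\int g^6\le\int(g_x^2+g_y^2)\int g^4$ of Del Pino and Dolbeault \cite{DD}. Schwarz symmetrization combines the two into
$$
\pi(1-\beta_k')\int g^6dm\le\int(g_x^2+g_y^2)\,dx\,dy\ \int g^4dm .
$$
Since $\int g^4dm=2\pi\chi\tau$ and $\chi\le2(1-\beta_k')$, we get $\tau I'\ge3(1-\beta_k')I/\chi\ge\frac32I$. \qed

\emph{Existence when $\Sigma\ne\{p_k\}$.} In this case $\Sigma$ is not contractible. Suppose there is no ancient solution. By Theorem \ref{est}(iii), $\osc S_T\psi\to\infty$ as $T\to\infty$, uniformly in $\psi$.

Embed $S^2$ in $\mathbb R^3$, and let $b(\psi)$ be the center of mass of $\omega_0+\ddb\psi$. Choose a neighborhood $\mathcal U\subset\mathbb R^3$ of $\Sigma$ which retracts onto $\Sigma$. By Lemma \ref{conc} there is $T_0\ge4$ such that $b(S_T\psi)\in\mathcal U$ for all $\psi$ and all $T\ge T_0$.

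For $q\in\Sigma$ and $\delta>0$, the function $\xi=\chi\log(d(\cdot,q)^2+\delta)$ is smooth and $\omega_0$-psh. Define $\psi_q$, of mean zero, by
$$
T_0(\omega_0+\ddb\psi_q)=c_{q,\delta}\,e^{-\xi}\mu .
$$
It depends continuously on $q$. Since $\int d(\cdot,q)^{-2\chi}d\mu=\infty$, Dini's theorem shows that $c_{q,\delta}\to0$ uniformly on $\Sigma$ as $\delta\to0$.

Along the flow, $\Box(\dot\vp+\xi)=-\tr_\omega(\omega_0+\ddb\xi)\le0$. We apply the maximum principle to the approximating flows which start at time $-T_0$ from multiples of $e^{-\xi}\mu_\epsilon$. In the limit we obtain
$$
\omega_0+\ddb S_{T_0}\psi_q\le c_{q,\delta}\,d(\cdot,q)^{-2\chi}\mu .
$$
So for small $\delta$ the map $q\mapsto b(S_{T_0}\psi_q)$ is close to the inclusion $\Sigma\subset\mathcal U$, and is homotopic to it. Fix such a $\delta$.

By Lemma \ref{mono}, the densities of $\omega_0+\ddb S_T\psi_q$ with respect to $m$ are bounded in $L^{3/2}(m)$, uniformly in $T\ge T_0$ and $q\in\Sigma$. These measures cannot concentrate at a point of $\mathbb C$. By Lemma \ref{conc}, $b(S_T\psi_q)\to p_k$ uniformly in $q$. Composing with the retraction, we find that $\Sigma$ is contractible, a contradiction.

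\emph{Nonexistence when $\Sigma=\{p_k\}$.} Suppose $\omega$ is ancient, and write its rescalings as $\omega_\lambda=f_\lambda m$, where $f_\lambda=f_\lambda(z,\tau)$. Lemma \ref{mono} gives, for $\lambda\ge1$,
$$
0<I(1)\le\int f_\lambda(\cdot,1)^{3/2}dm\le2\pi\chi\,\sup f_\lambda(\cdot,1)^{1/2}.
$$
We shall show that the right side tends to zero as $\lambda\to\infty$.

Let $B\subset\mathbb C$ be a disc of radius $r$. We allow either a fixed disc, or a disc $B(z_0,|z_0|/4)$ with $|z_0|$ large. In the second case the constants below are independent of $z_0$. Let $a_B(\tau)$ be the Lebesgue mean of $\log f_\lambda$ over $2B$. It is nondecreasing in $\tau$ because $R\ge0$. Since $\kappa\ge0$ has mass $\chi$, (\ref{green}) gives
\begin{equation}\label{local}
\log f_\lambda(z,\tau)=a_B(\tau)+\int_{3B}\log\frac{25r^2}{|z-w|^2}\,d\kappa(w)+O(1),\qquad z\in2B .
\end{equation}
The integral is nonnegative, so the area bound gives $e^{a_B(2)}m(B)\le C$.

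We have $\chi+\beta(q)<1$ for all $q\in\mathbb C$. By (\ref{local}) and Jensen's inequality, the measure $\omega_\lambda(-2)|_{2B}$, carried to the unit disc by an affine map, has density bounded in $L^p$ for some $p>1$. Moreover
$$
2\pi\int_1^2\kappa\,d\tau=\omega_\lambda(-2)-\omega_\lambda(-1)\le\omega_\lambda(-2).
$$
Averaging (\ref{local}) in time, we find for $z\in B$
$$
\log f_\lambda(z,1)\le\int_1^2\log f_\lambda(z,\tau)\,d\tau\le a_B(2)+C .
$$
Discs of the second kind give $f_\lambda(z_0,1)\le C/m(B)\le C|z_0|^{2\beta_k'-2}$, uniformly in $\lambda$. For a fixed disc, Lemmas \ref{einstein} and \ref{conc} give $a_B(2)\to-\infty$ as $\lambda\to\infty$. Hence $\sup f_\lambda(\cdot,1)\to0$. This contradiction proves Theorem \ref{sphere}. \qed

\subsection{Proof of Theorem \ref{ty}}

Let $D=\{\sigma=0\}$ and $M=X\setminus D$. We recall the theorem of Tian and Yau \cite{TY}, with the decay rate due to Hein \cite{He}; see \cite[\S3]{HSVZ}. There is a metric on $-K_X$ whose curvature $\omega_0$ is positive and restricts to a Ricci-flat metric on $D$, with the following property. Put $y=-\log|\sigma|^2$ and $\nu=e^y\mu$, and scale $\mu$ so that
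\begin{equation}\label{calabi}
\sqrt{-1}\,\partial y\wedge\bar\partial y\wedge\omega_0^{n-1}=\big(1+O(e^{-y/2})\big)\,\nu\qquad\hbox{near }D .
\end{equation}
Then $\omega_{TY}=\ddb u$ for a smooth function $u$ on $M$ such that, for some $\delta>0$,
\begin{equation}\label{tyasy}
(\ddb u)^n=\nu,\qquad u=U_0(y)+O(e^{-\delta\sqrt y})\ \hbox{ near }D,\qquad U_0(y)=\frac{n}{n+1}\,y^{1+\frac1n}.
\end{equation}

In terms of $v=\vp+\tau y$, the flow on $M$ is $\dot v=\log\big((\ddb v)^n/\nu\big)$, and $u$ is a stationary solution. We construct a subsolution by closing the end of $M$ with a family of cigars. In what follows $\tau\ge\tau_0$, where $\tau_0$ is large.

\emph{The subsolution.} Let $\operatorname{Li}_2(s)=\sum_{l\ge1}s^l/l^2$ and define
$$
G(x,\tau)=\frac{x^{n+1}}{n+1}+\operatorname{Li}_2(e^{x-\tau}),\qquad
U(y,\tau)=\max_{0\le x\le\tau}\big(xy-G(x,\tau)\big).
$$
For $y\ge2$ the maximum is attained at the point $x\in(1,\tau)$ where $y=x^n-\log(1-e^{x-\tau})$. There $U_y=x$, $U_{yy}=1/G_{xx}$ and $\partial_tU=\log(1-e^{x-\tau})$. Since $nx^{n-1}\ge1$,
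$$
nU_y^{n-1}U_{yy}=\Big(1+\frac{e^{x-\tau}}{nx^{n-1}(1-e^{x-\tau})}\Big)^{-1}\ge1-e^{x-\tau}.
$$
By (\ref{calabi}), it follows that for large $y$
\begin{equation}\label{outer}
(\ddb U)^n\ge(1-Ce^{-y/2})\,e^{\partial_tU}\nu .
\end{equation}

The definition of $U$ also gives
\begin{equation}\label{Ubounds}
-G(\tau,\tau)\le U-\tau y\le0,\qquad U\le U_0,\qquad U\ge U_0-2e^{-\tau/2}\ \hbox{ if }y\le(\tau/2)^n .
\end{equation}
The function $U-\tau y$ tends to $-G(\tau,\tau)$ as $y\to\infty$, and its $t$-derivative is $x^n\le\tau^n$.

Now put $Y=\sqrt\tau$ and
$$
v_1=(1-\tau^{-4})u-\tau^{-1},\qquad v_2=U(y,\tau)-\tau^{-4}U_0(2Y)-\tau^{-1}.
$$
Since $u$ is bounded below, $\partial_tv_1=-4\tau^{-5}u-\tau^{-2}\le n\log(1-\tau^{-4})$. So $v_1$ is a subsolution on $M$. The function $\tau^{-4}U_0(2Y)$ decreases in $\tau$, so $\partial_tv_2\le\partial_tU-\tau^{-2}$. By (\ref{outer}), $v_2$ is a subsolution where $y\ge Y$.

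On $\{Y\le y\le3Y\}$, (\ref{tyasy}) and (\ref{Ubounds}) give
$$
v_1-v_2=\tau^{-4}\big(U_0(2Y)-U_0(y)\big)+O(e^{-\delta\tau^{1/4}}).
$$
This is positive near $y=Y$ and negative near $y=3Y$. Define $\underline v$ to be $v_1$ for $y\le Y$, $\max(v_1,v_2)$ for $Y\le y\le3Y$, and $v_2$ for $y\ge3Y$. Then $\underline\vp=\underline v-\tau y$ extends to a continuous subsolution of (\ref{flow}) on $X\times(-\infty,-\tau_0]$. Also $\underline v\le u$, and $\underline v\to u$ locally uniformly on $M$ as $t\to-\infty$.

\emph{The solution.} Let $\vp^T$ be the solution with $\vp^T(-T)=\underline\vp(-T)$, and let $v^T=\vp^T+\tau y$. We have $v^T\ge\underline v$ by comparison. Since $v^T-u\to-\infty$ at $D$, the maximum principle gives $v^T\le u$.

An upper bound for a $\tau\omega_0$-psh function on a fixed open set bounds it above on $X$. So the $\vp^T$ are locally uniformly bounded, and a subsequence converges as $T\to\infty$. Continuing the limit up to $t=0$, we obtain a smooth ancient solution with
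$$
\underline v\le v\le u\qquad\hbox{for }\tau>\tau_0 .
$$

Hence $\vp/\tau\to-y$ on $M$, which gives $\omega/\tau\to2\pi[D]$ and $\sup\vp=O(\tau)$. Evaluating $\vp\le u-\tau y$ at $y=\tau^n$, and using (\ref{Ubounds}) for the lower bound, we get
$$
\inf\vp=-\frac{\tau^{n+1}}{n+1}+O(1).
$$

\emph{Smooth convergence.} At each point $v$ is concave in $t$ and bounded as $t\to-\infty$. So $\dot v\le0$, that is $\omega^n\le\nu$.

The parabolic Schwarz lemma gives $\Box\log\tr_\omega\omega_0\le(A-1)\tr_\omega\omega_0$ for a constant $A>1$ depending on $\omega_0$. For $\tau\ge A$ put $H=\vp+(\tau-A)\dot\vp$. Then $\Box H=A\tr_\omega\omega_0-n$, and concavity gives $H\ge\vp(-A)\ge-C$. So $P=\log\tr_\omega\omega_0-H$ satisfies $\Box P\le n-e^{P-C}$ on $X\times(-\infty,-A]$. Because the time interval is infinite, this forces $P\le C+\log n$.

Finally $H=v-Ay+(\tau-A)\dot v\le u-Ay$. Thus $\tr_\omega\omega_0$ is bounded on compact subsets of $M$. Together with $\omega^n\le\nu$, this makes $\omega$ uniformly equivalent to $\omega_0$ there. The interior estimates of \cite{SW} now give $\omega(t)\to\ddb u$ in $C^\infty_{loc}(M)$. \qed

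\subsection{Proof of Theorem \ref{est}}

We first prove (i) for the smooth approximating flows. Put $S=\Ric-\theta$. Differentiating (\ref{flow}) gives
\begin{equation}\label{Fid}
\ddb F=\omega-\tau S,\qquad \partial_\tau F=\tau R,\qquad \Box F=-n .
\end{equation}
Since $\theta\ge0$, the Bochner formula gives, for every real function $h$,
\begin{equation}\label{bochner}
\Box|\nabla h|^2\le2\operatorname{Re}\langle\nabla\Box h,\nabla h\rangle-|\nabla\bar\nabla h|^2 .
\end{equation}
For $\tau\le T/2$, (\ref{concave}) gives $\tau R\ge-n$. Therefore
\begin{equation}\label{oneside}
\partial_\tau F\ge-n,\qquad \Delta F\le2n .
\end{equation}

Fix $\tau_1\le T/4$, and add a constant to $\vp$ so that $\min F=0$ at $\tau=\tau_1$. Let $L\in[2\tau_1,T/2]$, to be chosen later. We work on the interval $\tau_1\le\tau\le L$ and put
$$
s=L-\tau,\qquad w=F-n\tau+4nL .
$$
Then $\Box w=0$, and $w\ge2nL$ by (\ref{oneside}).

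\emph{The gradient.} Let $\ell=\log w$ and $Q=|\nabla\ell|^2$. Then $\Box\ell=Q$ and $\Delta\ell\le L^{-1}-Q$. By (\ref{bochner}),
$$
\Box Q\le2\operatorname{Re}\langle\nabla Q,\nabla\ell\rangle-\frac1n\big(Q-L^{-1}\big)_+^2 .
$$
The maximum principle gives
\begin{equation}\label{Q}
Q\le\frac1L+\frac ns\le\frac{n+1}{s}.
\end{equation}

\emph{The scalar curvature.} Let $Z=-\tau\Delta F=\tau^2R-n\tau$. By (\ref{Fid}),
$$
\Box\Delta F=\langle S,\ddb F\rangle=\frac1\tau\big(\Delta F-|\nabla\bar\nabla F|^2\big),
$$
and so $\Box Z=|\nabla\bar\nabla F|^2$. By (\ref{bochner}), the function $W=Z+2|\nabla F|^2$ satisfies
$$
\Box W\le-|\nabla\bar\nabla F|^2\le-\frac{Z^2}{nL^2}.
$$

The function $sW/w^2$ vanishes at $s=0$. At a positive maximum we have $\nabla\log W=2\nabla\ell$, and hence
$$
0\le\Box\log\frac{sW}{w^2}=\frac1s+\frac{\Box W}{W}+2Q\le\frac{2n+3}{s}-\frac{Z^2}{nL^2W}.
$$
If $Z\le|\nabla F|^2$ at this point, then $sW/w^2\le3sQ\le3(n+1)$. Otherwise $Z\ge W/3$, and so $sW\le9n(2n+3)L^2\le C_nw^2$. In both cases $sW/w^2\le C_n$ everywhere.

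At $\tau=\tau_1$ we have $s\ge L/2$ and $F=\hat F$. Using $\tau R\ge-n$ once more, we obtain
$$
|\nabla F|^2+\tau_1^2|R|\le C_n\Big(L+\frac{\hat F^2}{L}\Big)\qquad\hbox{for every }L\in[2\tau_1,T/2].
$$
At a given point choose $L=\min(2\tau_1+\hat F,\,T/2)$. This proves (i) for the smooth flows.

\emph{Passage to the limit.} The functions $F_\epsilon$ converge smoothly to $F$ away from $\beta$, so we only need to control $\min F_\epsilon$. We use the identity
\begin{equation}\label{phiF}
\partial_\tau\Big(\frac{\vp}{\tau}\Big)=-\frac{F}{\tau^2}.
\end{equation}
It shows that the average of $F$ over $[\tau_1,2\tau_1]$, for the probability measure $2\tau_1\tau^{-2}d\tau$, is $2\vp(-\tau_1)-\vp(-2\tau_1)$. The same holds for $F_\epsilon$, so these averages converge uniformly on $X$.

By (\ref{oneside}) the average of $F$ is at least $F|_{\tau_1}-n\tau_1$, and the average of $F_\epsilon$ is at most $F_\epsilon|_{2\tau_1}+n\tau_1$. Since $\Box F_\epsilon=-n$, we also have $\min F_\epsilon|_{\tau_1}\ge\min F_\epsilon|_{2\tau_1}-n\tau_1$. Hence
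$$
\liminf_{\epsilon\to0}\ \min F_\epsilon|_{\tau_1}\ge\inf F|_{\tau_1}-3n\tau_1 .
$$
So (i) holds for $\vp$, with a larger $C_n$.

\emph{Integrating backward.} Let $T\ge4$ and suppose $|\vp(-1)|\le A$, where $A\ge1$. Comparison bounds $\vp$ on compact subintervals of $[-1,0)$, and gives $|\vp|\le CA$ on $[-1,-1/4]$. By (\ref{concave}), at $\tau=1/2$ we have $|F|\le A_1$ with $A_1=CA$. For $1/2\le\tau\le T/4$, (\ref{oneside}) gives $\inf F\ge-A_1-n\tau$. So the function
$$
\Phi=F+A_1+(n+1)\tau
$$
satisfies $\Phi\ge\hat F+\tau$. By (i) and (\ref{Fid}), at each point away from $\beta$,
$$
\tau\,\partial_\tau\Phi=\tau^2R+(n+1)\tau\le\frac N2\Big(\Phi+\frac{\Phi^2}{T}\Big),
$$
where $N\ge2$ depends only on $n$. As long as $\Phi\le T$, the right side is at most $N\Phi$. Therefore $\Phi\le C_1A\tau^N$ whenever $1/2\le\tau\le T/4$ and $C_1A\tau^N<T$. In this range (\ref{phiF}) gives
$$
|\vp|+\tau^2|R|\le CA\tau^N .
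$$
As $T\to\infty$ the range exhausts $[1/2,\infty)$. This proves (ii), and (iii) follows from the compactness statement in the preliminaries. \qed

\end{document}
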